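\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{axiom}[thm]{Axiom}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\Z}{\mathbb{Z}}

\title{Big Cohen-Macaulay Algebras and the Algebra Axiom\\ via Witt Vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof of R.G.'s theorem that a local domain has a Dietz closure satisfying the Algebra Axiom exactly when it has a big Cohen-Macaulay algebra. We construct the algebra directly in every characteristic. In mixed characteristic, a dimension count on Witt coordinates replaces perfectoid spaces and prisms.

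We also exhibit a Dietz closure that satisfies the Algebra Axiom and is contained in no big Cohen-Macaulay algebra closure. This explains why our proof does not follow the original one.
\end{abstract}

\section{Introduction}

Big Cohen-Macaulay modules were introduced by Hochster \cite{Ho75} as a way to prove the homological conjectures. Big Cohen-Macaulay algebras were constructed by Hochster and Huneke in equal characteristic \cite{HH92,HH95}, and by Andr\'e in mixed characteristic using perfectoid spaces \cite{An18}.

Dietz \cite{Di} characterized the existence of a big Cohen-Macaulay module by axioms on a closure operation. R.G.\ \cite{RG} added the Algebra Axiom and stated the corresponding result for algebras, which we prove here.

\begin{mainthm}[Theorem \ref{existence}, Proposition \ref{closure}]
For a local domain $R$, the following are equivalent:
\begin{enumerate}
\item Some Dietz closure on $R$ satisfies the Algebra Axiom.
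\item $R$ has a big Cohen-Macaulay algebra.
\end{enumerate}
\end{mainthm}

The argument for $(1)\Rightarrow(2)$ in \cite{RG} alternates Dietz's module modifications with symmetric algebras. It has two gaps, described in Section \ref{example}, and a stronger statement derived there by the same method is false. The only complete proofs of this implication that we know deduce it from the existence theorems above. We do not quote those theorems. We prove from the beginning that (2) always holds, making no use of (1), and then prove $(2)\Rightarrow(1)$. Apart from basic commutative algebra and Witt vectors, we cite only a lemma on completions and, in equal characteristic $0$, Artin approximation.

The closest earlier work, and the shortest treatment of mixed characteristic known to us, is Ma's note \cite{Ma}, which builds on \cite{An20}. It views $R$ as a component of a complete intersection and takes Andr\'e's flatness lemma as its input. We keep that outline and simplify it in two ways.
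\begin{itemize}
\item We replace the flatness lemma by Proposition \ref{witt}, whose proof consists of recognizing a system of parameters in a regular local ring. The conclusion is known by prismatic methods (compare \cite[Theorem 4.25]{BMP}), and our equations $\xi Y_i=f_i$ are those of the prismatic envelopes used by Bhatt and Scholze for the flatness lemma \cite[Theorem 7.14]{BS}. We have not seen this elementary proof elsewhere.
\item We choose the complete intersection so that $R$ maps to every one of its components. It is then unnecessary to show that a prescribed component survives the construction.
\end{itemize}
The localization of a product in Lemma \ref{component} is Gabber's trick \cite{Ga}, and the reducedness argument in Proposition \ref{witt} is the usual one for perfectoid rings. The passage to characteristic $0$ is Hochster's \cite{Ho75}, in the ultraproduct form of Aschenbrenner and Schoutens \cite{AS}. The implication $(2)\Rightarrow(1)$ follows the ideas of \cite{Di,RG}.

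In Section \ref{background}, we collect definitions and the results we cite. Section \ref{proof} contains the whole proof. In Section \ref{example}, which the proof does not use, we discuss the original argument and give the counterexample.

\section{Background}\label{background}

Rings are commutative with identity. Local rings are Noetherian, but algebras over them need not be. A sequence $x=x_1,\dots,x_d$ is \emph{weakly regular} on $B$ if each term is a non-zerodivisor modulo the earlier ones. It is \emph{regular} if, in addition, $(x)B\ne B$. A module or algebra over a local ring is \emph{big Cohen-Macaulay} if every system of parameters is regular on it.

\begin{defn}
Let $(R,m)$ be a local domain. A \emph{closure operation} assigns to each inclusion $N\subseteq M$ of finitely generated modules a submodule $N_M^\cl\supseteq N$ of $M$, in an idempotent and order-preserving way. It is a \emph{Dietz closure} if it has four further properties.
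\begin{enumerate}
\item (Functoriality) $f(N_M^\cl)\subseteq f(N)^\cl_{M'}$ for every linear map $f:M\to M'$.
\item (Semi-residuality) $0^\cl_{M/N}=0$ whenever $N_M^\cl=N$.
\item (Faithfulness) $m_R^\cl=m$.
\item (Generalized Colon-Capturing) We have $(Rv)_M^\cl\cap\ker f\subseteq (Jv)_M^\cl$ whenever $y_1,\dots,y_{j+1}$ is part of a system of parameters, $J=(y_1,\dots,y_j)$, and $f:M\to R/J$ is a surjection with $f(v)=y_{j+1}+J$.
\end{enumerate}
\end{defn}

\begin{defn}[{\cite[Definition 2.2]{Di}}]\label{phantom}
Let $\alpha:R\to M$ be injective, with $M$ finitely generated. Take a finite free presentation $\partial:P_1\to P_0$ of $M/\alpha(R)$, and a cocycle $\phi:P_1\to R$ representing the extension. We call $\alpha$ \emph{$\cl$-phantom} if $\phi$ lies in the closure, taken in $\Hom_R(P_1,R)$, of the image of $\Hom_R(P_0,R)$.
\end{defn}

\begin{axiom}[Algebra Axiom, \cite{RG}]
Whenever $\alpha:R\to M$ is $\cl$-phantom, so is the map $R\to\Sym^2(M)$ sending $1$ to $\alpha(1)^2$.
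\end{axiom}

\begin{lemma}[Bartijn--Strooker, {\cite[Corollary 8.5.3]{BH}}]\label{completion}
If one system of parameters of a local ring $(R,m)$ is regular on a module $B$, then the $m$-adic completion $\widehat B$ is big Cohen-Macaulay.
\end{lemma}

\begin{thm}[{\cite[Theorem 1.10]{Ar}}]\label{artin}
Let $k$ be a field and $x=x_1,\dots,x_d$ variables. If finitely many polynomial equations over $k[x]$ have a solution in $k[[x]]$, then they have a solution in an \'etale $k[x]$-algebra $H$ that admits a $k$-algebra map $H\to k$ killing $x$.
\end{thm}

\begin{remark}\label{perfection}
A sequence that is regular on each ring of a directed system is regular on the limit, and powers of a regular sequence are regular. Hence a regular sequence on an $\mathbb F_p$-algebra remains regular on its \emph{perfection}, the direct limit along Frobenius. Perfect rings are reduced.
\end{remark}

\begin{notation}
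For an $\mathbb F_p$-algebra $E$, let $W(E)$ be the ring of Witt vectors $(y_0,y_1,\dots)$ with $y_j\in E$ \cite[Chapter II, \S6]{Se}. It is functorial in $E$. The $j$th coordinate of a sum or product is a polynomial in the coordinates of index at most $j$, and the $0$th coordinate is a ring map $W(E)\to E$. The map $a\mapsto[a]=(a,0,0,\dots)$ is multiplicative, and
\begin{equation}\label{timesp}
p\cdot(y_0,y_1,\dots)=(0,y_0^p,y_1^p,\dots).
\end{equation}
So if $E$ is perfect, then $p$ is a non-zerodivisor on $W(E)$ and $W(E)/pW(E)=E$.
\end{notation}

\section{A construction of big Cohen-Macaulay algebras}\label{proof}

\begin{thm}\label{existence}
Every local domain $(R,m)$ has a big Cohen-Macaulay algebra. In particular, this holds if $R$ has a Dietz closure satisfying the Algebra Axiom.
\end{thm}

The proof occupies Sections \ref{reduction}--\ref{charzero}.

\subsection{Reduction to a complete intersection}\label{reduction}

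We may assume $d=\dim R\ge1$. Take a flat local map from $R$ to a complete local ring whose maximal ideal is generated by $m$ and whose residue field is perfect \cite[$0_{\mathrm{III}}$, 10.3.1]{EGA}, and pass to a $d$-dimensional domain quotient. Systems of parameters of $R$ remain systems of parameters. So we may assume that $R$ is complete with perfect residue field $k$.

By Cohen's theorem, $R$ is module-finite over a subring
\[
A=k[[x_1,\dots,x_d]],\qquad\text{or}\qquad A=W(k)[[x_2,\dots,x_d]]\ \text{ with }x_1=p.
\]
Write $R=A[z_1,\dots,z_l]$ with $z_i\in m$. Each $z_i$ has a power in $(x)R$. The determinant trick therefore gives a monic $F\in A[Z]$ that vanishes at every $z_i$ and satisfies $F\equiv Z^n$ modulo $(x)$. Let $S$ be the splitting algebra of $F$:
\[
S=A[T_1,\dots,T_n]\Big/\Big(\text{the $n$ coefficients of } F(Z)-\prod_{i=1}^n(Z-T_i)\Big).
\]

\begin{lemma}\label{splitting}
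The ring $S$ is complete and local. It is the quotient of $A[[T]]$ by $n$ elements which, together with $x$, form a system of parameters. For every minimal prime $Q$ of $S$, there is an $A$-algebra map $R\to S/Q$.
\end{lemma}

\begin{proof}
Each $T_i$ is a root of $F$, so $S$ is module-finite over $A$ and the $T_i$ are nilpotent modulo $(x)$. Also $S/(x,T)=k$. Since $A[[T]]$ is regular of dimension $n+d$, the first two assertions follow.

Thus $S$ is Cohen-Macaulay of dimension $d$, so $\dim S/Q=d$ and $A\subseteq S/Q$. Embed $R$ and $S/Q$ over $A$ in an algebraic closure of the fraction field of $A$. The image of $S/Q$ contains all the roots of $F$, hence all the $z_i$.
\end{proof}

By Lemmas \ref{splitting} and \ref{completion}, it is enough to prove:
\begin{equation}\tag{$*$}\label{goal}
\text{For some minimal prime $Q$ of $S$, there is an $S/Q$-algebra on which $x$ is regular.}
\end{equation}
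Let $Q_1,\dots,Q_s$ be the minimal primes of $S$. For each $j$, fix a non-unit $g_j\notin Q_j$ that lies in every $Q_i$ with $i\ne j$.

\begin{lemma}\label{component}
Let $p$ be a prime number. Suppose that $x$ is regular on a reduced $S$-algebra $B$, and that each $g_j$ has a $p^e$th root in $B$ for every $e$. Then \eqref{goal} holds.
\end{lemma}

\begin{proof}
The sum $g_1+\dots+g_s$ avoids all minimal primes, so it is part of a system of parameters of $S$. By Lemma \ref{completion}, its image in $\widehat B$ is nonzero. Hence $g_j\notin(x)^NB$ for some $j$ and $N$.

Choose $t_e\in B$ with $t_e^{p^e}=g_j$. The ideal $g_jQ_j$ is nilpotent and $B$ is reduced, so $t_eQ_j=0$ in $B$. Put
\[
t=(t_e)_e\in\prod_{e\ge0}B,\qquad B'=\Big(\prod_{e\ge0}B\Big)[1/t].
\]
Then $Q_jB'=0$. The sequence $x$ is weakly regular on $B'$, because weak regularity passes to products and localizations. If $(x)B'=B'$, there is a single $a\ge1$ with $t_e^a\in(x)B$ for all $e$. Taking $p^e\ge aN$ gives $g_j\in(x)^NB$, a contradiction.
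\end{proof}

If $R$ has characteristic $p>0$, the perfection of $S$ satisfies the hypotheses of Lemma \ref{component}, by Lemma \ref{splitting} and Remark \ref{perfection}. This proves Theorem \ref{existence} in characteristic $p$.

\subsection{Mixed characteristic}

\begin{prop}\label{witt}
If $A=W(k)[[x_2,\dots,x_d]]$, then there is an $S$-algebra $B$ as in Lemma \ref{component}.
\end{prop}

\begin{proof}
Add to the presentation in Lemma \ref{splitting} one variable and one equation for each of $p,g_1,\dots,g_s$. With $c=n+s$, this gives
\[
S=W(k)[[X_1,\dots,X_{d+c}]]/(\xi,f_1,\dots,f_c),\qquad \xi=p-X_1,
\]
where $X_i\mapsto x_i$ for $i\le d$ and each $g_j$ is the image of a variable. Subtracting multiples of $\xi$, we may assume that the $f_i$ have constant term $0$. Let $\bar f_i$ be the reduction of $f_i$ in $\Gamma=k[[X]]$. Since $S/(x)$ is Artinian, the ideal $(X_1,\dots,X_d,\bar f_1,\dots,\bar f_c)$ is primary to $(X)$.

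The $W(k)$-algebra map $W(k)[X]\to W(\Gamma/(X)^N)$ with $X_i\mapsto[X_i]$ kills $(X)^N$. In the inverse limit over $N$, we obtain a map $W(k)[[X]]\to W(\Gamma)$ whose $0$th coordinate is reduction modulo $p$. We use it to regard $\xi$ and the $f_i$ as Witt vectors.

\medskip\noindent\emph{Step 1: We make each $f_i$ divisible by $\xi$.}
Take variables $Y_{ij}$ for $1\le i\le c$ and $j\ge0$, and put $Y_i=(Y_{i0},Y_{i1},\dots)\in W(\Gamma[Y])$. Write
\[
\xi Y_i-f_i=(G_{i0},G_{i1},\dots),\qquad G_{ij}\in\Gamma[Y_{i0},\dots,Y_{ij}].
\]
Setting $X=0$ turns the left side into $pY_i$. Taking $0$th coordinates and using \eqref{timesp}, we find
\begin{equation}\label{coordinates}
G_{i0}=-X_1Y_{i0}-\bar f_i,\qquad\quad G_{ij}\equiv Y_{i,j-1}^{\,p}\pmod{(X)}\quad\text{for }j\ge1.
\end{equation}

Let $\Gamma_r$ be the localization of $\Gamma[Y_{ij}:j\le r]$ at the ideal generated by all the $X$'s and $Y$'s. It is regular of dimension $d+c+c(r+1)$. Its maximal ideal contains the following list of exactly that many elements:
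\[
G_{ij}\quad(1\le i\le c,\ 0\le j\le r),\qquad X_1,\dots,X_d,\qquad Y_{1r},\dots,Y_{cr}.
\]
By \eqref{coordinates}, a prime containing the list contains the $\bar f_i$, hence all the $X$'s, hence all the $Y$'s. So the list is a system of parameters, and therefore a regular sequence. In particular, $X_1,\dots,X_d$ is regular on $E_r=\Gamma_r/(G_{ij}:j\le r)$.

Let $E$ be the perfection of $\varinjlim_r E_r$. By Remark \ref{perfection}, $X_1,\dots,X_d$ is regular on $E$. By construction, $f_i=\xi Y_i$ in $W(E)$.

\medskip\noindent\emph{Step 2: We divide by $\xi$.}
The ring $B_0=W(E)/(\xi)$ is now an $S$-algebra, with $B_0/pB_0=E/X_1E$. It has no $p$-torsion. Indeed, if $pa=\xi b$ in $W(E)$, then $X_1$ kills the image of $b$ in $E$. So $b=pb'$ for some $b'$, and $a=\xi b'$.

Put $B=B_0/\bigcap_Np^NB_0$. This ring is $p$-adically separated, it still has no $p$-torsion, and $B/pB=E/X_1E$. Hence $p,x_2,\dots,x_d$ is regular on $B$. The elements $[X_i^{1/p^e}]$ provide the required roots of the $g_j$.

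To see that $B$ is reduced, suppose that $b\in B$ and $b^p=0$. Let $\pi=[X_1^{1/p}]$, so that $\pi^p=p$ in $B$. Since $E$ is perfect, an element of $E$ whose $p$th power lies in $X_1E$ lies in $X_1^{1/p}E$. Thus $b\in\pi B+pB=\pi B$, say $b=\pi b_1$. Then $pb_1^p=0$, so $b_1^p=0$. Repeating, we get $b\in\bigcap_N\pi^NB=0$.
\end{proof}

\subsection{Equal characteristic $0$}\label{charzero}

Let $A=k[[x]]$ with $k$ of characteristic $0$. Consider the directed set of finitely generated $\Z[x]$-subalgebras $C\subseteq A$ that contain the coefficients of $F$.

Each $C$ has a $\Z[x]$-algebra map $\rho_C:C\to k_C[[x]]$ with $k_C$ a finite field. To see this, apply Theorem \ref{artin} to a presentation of $C$, obtaining maps $C\to H\to k$. These data descend to a finitely generated subring $k_0\subseteq k$. That is, we have maps $C\to H_0\to k_0$, where $H_0$ is \'etale over $k_0[x]$ and the second map is a $k_0$-algebra map killing $x$. Let $k_C$ be the quotient of $k_0$ by a maximal ideal. By \'etaleness, $H_0\to k_C$ lifts to a $k_0[x]$-algebra map $H_0\to k_C[[x]]$, which gives $\rho_C$.

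Let $D_C$ be generated over $k_C[[x]]$ by the roots of $\rho_C(F)$ in an algebraic closure of the fraction field. It is a complete local domain of positive characteristic with system of parameters $x$. By Section \ref{reduction}, it has a big Cohen-Macaulay algebra $B_C$.

Choose an ultrafilter containing each set $\{C:C\supseteq C_0\}$, and let $D$ and $B$ be the ultraproducts of the $D_C$ and the $B_C$. By \L o\'s's theorem, $D$ is a domain and $x$ is regular on the $D$-algebra $B$. The $\rho_C$ define a $\Z[x]$-algebra map $A\to D$, and $F$ splits into linear factors over $D$. So this map extends to $S\to D$. The kernel is prime, and therefore contains a minimal prime of $S$. This proves \eqref{goal} and completes the proof of Theorem \ref{existence}. \qed

\subsection{The closure defined by a big Cohen-Macaulay algebra}

The next result gives $(2)\Rightarrow(1)$. We do not assume associativity, which costs nothing and is useful in Section \ref{example}.

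\begin{prop}\label{closure}
Let $B$ be a big Cohen-Macaulay module over a local domain $R$, equipped with a commutative $R$-bilinear product that has an identity $1$. Define
\[
N_M^{\cl_B}=\{u\in M:\ u\otimes1=0\text{ in }(M/N)\otimes_RB\}.
\]
Then $\cl_B$ is a Dietz closure satisfying the Algebra Axiom. An injection $\alpha:R\to M$ is $\cl_B$-phantom if and only if some $R$-linear map $\lambda:M\to B$ sends $\alpha(1)$ to $1$.
\end{prop}

\begin{proof}
If $u\otimes1=0$, then $u\otimes b=0$ for every $b\in B$. Hence $(M/N)\otimes B=(M/N_M^{\cl_B})\otimes B$, which gives idempotence. Faithfulness holds because $mB\ne B$. The remaining properties, apart from colon-capturing, are immediate from the definition.

For colon-capturing, let $u\in(Rv)_M^{\cl_B}\cap\ker f$, and write $u\otimes1=v\otimes b$ in $M\otimes B$. Applying $f$ gives $y_{j+1}b\in JB$. So $b\in JB$, and $u\in(Jv)_M^{\cl_B}$.

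In the notation of Definition \ref{phantom}, we have $\Hom_R(P_i,R)\otimes B=\Hom_R(P_i,B)$. So $\alpha$ is phantom exactly when the composite of $\phi$ with $R\to B$ factors through $\partial$. Since $M$ is the pushout of $\phi$ and $\partial$, this says that $R\to B$ extends to a map $\lambda:M\to B$.

Given such a $\lambda$, the rule $uv\mapsto\lambda(u)\lambda(v)$ defines a linear map $\Sym^2(M)\to B$ sending $\alpha(1)^2$ to $1$. The map $R\to B$ is injective, since every nonzero element of $m$ is a parameter. So $R\to\Sym^2(M)$ is injective, and it is phantom by the criterion just proved.
\end{proof}

\section{The Algebra Axiom in characteristic $p>0$}\label{example}

The proof of \cite[Theorem 3.3]{RG} takes the direct limit of a system whose steps are
\[
T\longrightarrow B\longrightarrow\Sym(B)/(1-u).
\]
Here $T$ is an algebra, $B$ is obtained from $T$ by module modifications, and $u$ is the image of $1$. There are two gaps.

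First, these maps are only $R$-linear. Over the fraction field, the target is a polynomial ring, and $T$ embeds in the polynomials of degree at most $1$. So the composite is not multiplicative once $T$ has rank greater than $1$, and the limit has no evident ring structure.

Second, the proof needs high symmetric powers of a phantom extension $M$ to be phantom. Iterating the axiom gives $\Sym^2(\Sym^2M)$, of which $\Sym^4M$ is only a quotient. The following example shows that the needed statement does not follow from the axioms.

\begin{prop}\label{counter}
Let $k$ be algebraically closed of characteristic $3$, let $X$ be a generic $4\times4$ matrix, and let $R=k[[X]]/(\det X)$. There are a Dietz closure $\cl$ on $R$ satisfying the Algebra Axiom and a $\cl$-phantom map $R\to\Lambda$, $1\mapsto\varepsilon$, such that:
\begin{enumerate}
\item The map $R\to\Sym^n(\Lambda)$, $1\mapsto\varepsilon^n$, is not $\cl$-phantom for any sufficiently large $n$.
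\item No linear map from $\Lambda$ to a big Cohen-Macaulay algebra sends $\varepsilon$ to $1$.
\end{enumerate}
\end{prop}

\begin{proof}
The ring $R$ is a normal domain and is strongly F-regular \cite[\S7]{HH94}. The latter means that for every $c\ne0$, there are $q=3^e$ and an $R$-linear map $\sigma:R^{1/q}\to R$ with $\sigma(c^{1/q})=1$.

Let $M=\operatorname{coker}(\adj X)$, a maximal Cohen-Macaulay module of rank $3$. It is indecomposable: otherwise $\adj X$, and hence $X$, would be equivalent to a block diagonal matrix, and $\det X$ would factor. By \cite[Theorem A]{BLV}, the endomorphism ring of $\bigoplus_{a=1}^4\operatorname{coker}(\bigwedge^aX)$ is maximal Cohen-Macaulay in every characteristic. Hence so is its direct summand $\Lambda=\End_R(M)$.

Give $\Lambda$ the product $\frac12(ab+ba)$, whose identity is $\varepsilon=\mathrm{id}_M$. By Proposition \ref{closure}, $\cl=\cl_\Lambda$ is a Dietz closure satisfying the Algebra Axiom, and $R\to\Lambda$ is $\cl$-phantom.

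We claim that $R\to\Lambda$ does not split. By normality, the characteristic polynomial of any $a\in\Lambda$ has coefficients in $R$. Modulo $m$ it has the form $(Z-\gamma)^3$, since otherwise Hensel's lemma would decompose $M$. Thus $\tr(a)\equiv3\gamma=0$ modulo $m$. The trace pairing identifies $\Lambda$ with $\Hom_R(\Lambda,R)$, because $\Lambda$ is reflexive and the pairing is perfect in codimension $1$. So every linear map $\Lambda\to R$ sends $\varepsilon$ into $m$, proving the claim.

Now fix $c\ne0$, with $q$ and $\sigma$ as above. For $n\ge q$, no linear map $\mu:\Sym^n(\Lambda)\to R$ sends $\varepsilon^n$ to $c$. Otherwise
\[
a\longmapsto\sigma\big(\mu(a^q\varepsilon^{n-q})^{1/q}\big),
\]
with products taken in $\Sym(\Lambda)$, would be an $R$-linear splitting.

Since $\Lambda$ is finitely generated and torsion-free, it has a linear map to $R$ that is nonzero on $\varepsilon$. With the criterion of Proposition \ref{closure}, this proves (1). A big Cohen-Macaulay algebra $B$ has a linear map to $R$ that is nonzero on $1$, by solidity \cite[2.4]{Ho94}. A map $\Lambda\to B$ with $\varepsilon\mapsto1$ would induce maps $\Sym^n(\Lambda)\to B$ with $\varepsilon^n\mapsto1$ for all $n$. This proves (2).
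\end{proof}

By (2) and Proposition \ref{closure}, $\cl$ is not contained in $\cl_B$ for any big Cohen-Macaulay algebra $B$. Since $R\to\Lambda$ is phantom but not split, $\cl$ is also nontrivial on a ring where tight closure is trivial. So Proposition 4.1 and Theorem 4.3 of \cite{RG} are false as stated, although the main theorem of that paper is true.

\end{document}
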